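\documentclass[11pt,a4paper]{amsart}
\usepackage[a4paper,textwidth=15.2cm,textheight=25.0cm,centering]{geometry}
\usepackage{mathtools,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Sph}{\mathbb S}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cW}{\mathcal W}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\CV}{\mathrm{CV}}
\newcommand{\Val}{\mathrm{Val}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Orth}{\mathrm O}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}

\title{An Irreducibility Theorem for Valuations on Spherical Convex Sets}
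\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\geq2$, we determine the irreducible constituents of the space of all continuous valuations on closed convex subsets of $\Sph^n$ under the projective action of $\GL(n+1,\R)$. No invariance is imposed on the valuations. Those that change sign under the antipodal map split into $2n$ inequivalent irreducible subspaces, and each closed invariant space of such valuations is spanned by some of these. Of the $2n$ subspaces, $n+1$ are generated by Crofton integrals over hemispheres and $n-1$ are defined by vanishing conditions. In particular, smooth odd valuations have a unique projectively invariant decomposition by degree. The even valuations, which are the valuations on real elliptic space, form a representation of length $7n-5$, and we identify all of its composition factors. The trivial representation occurs $n+1$ times, which recovers the spherical Hadwiger theorem. These results are the spherical counterpart of Alesker's irreducibility theorem.
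\end{abstract}

\maketitle

\section{Introduction}

Two theorems organize the theory of continuous translation-invariant valuations on Euclidean convex bodies. Hadwiger \cite{Hadwiger} found those that are also invariant under rotations. Alesker \cite{AleskerIrr} described all of them: each degree of McMullen's decomposition \cite{McMullenEuler} splits by parity into irreducible representations of the general linear group. This settled McMullen's conjecture on mixed volumes \cite{McMullenCont} and became the basis of the modern theory. We prove the counterpart of Alesker's theorem on the sphere.

The counterpart of Hadwiger's theorem was obtained only recently. Continuous rotation-invariant spherical valuations were classified by Knoerr \cite{KnoerrSphere} and by Wang and Wu \cite{WangWu}; see also \cite{LotzOrtho}. Fu \cite{Fu} and Lotz \cite{LotzMonotone} replaced continuity by monotonicity, and hyperbolic classifications are due to Fu \cite{Fu} and Knoerr \cite{KnoerrHyp}. These results concern a space of dimension $n+1$ and leave open the structure of the space of all valuations. Since the sphere has neither translations nor dilations, there is no evident notion of degree. There is, however, a large group that preserves convexity, namely the linear group acting on rays.

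Throughout, $n\geq2$, $m=n+1$, and $G=\GL(m,\R)$. Let $\K$ be the family of sets $C\cap\Sph^n$, where $C\subseteq\R^m$ is a closed convex cone. With the Hausdorff topology and with $\varnothing$ isolated, $\K$ is compact. Its \emph{proper} members are those contained in an open hemisphere. A \emph{valuation} is a function $\mu:\K\to\mathbb C$ with $\mu(\varnothing)=0$ and
\[
 \mu(K)+\mu(L)=\mu(K\cup L)+\mu(K\cap L)\qquad(K,L,K\cup L\in\K).
\]
The continuous valuations form a Banach space $\CV$ under the supremum norm. The group $G$ acts on $\K$ through its action on cones, and it acts continuously on $\CV$ by $(g\mu)(K)=\mu(g^{-1}K)$. We have $\CV=\CV^+\oplus\CV^-$, where $\CV^\pm$ consists of the \emph{even} and \emph{odd} valuations, $\mu(-K)=\pm\mu(K)$. We call $\mu$ \emph{smooth} if $g\mapsto g\mu$ is smooth. By Proposition~\ref{prop:regularity}, this agrees with smoothness in Alesker's theory of valuations on manifolds.

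We define two families of closed invariant subspaces of $\CV^-$. For $0\leq k\leq n$, let $\cH_k$ be the manifold of closed hemispheres of great $(n-k)$-spheres; thus $\cH_n=\Sph^n$. A smooth measure $\rho$ on $\cH_k$ that changes sign under $H\mapsto-H$ defines an odd valuation, given on proper sets by the Crofton integral
\begin{equation}\label{eq:crofton}
 \mu_\rho(K)=\int_{\cH_k}\one_{\{K\cap H\neq\varnothing\}}\dd\rho(H).
\end{equation}
Let $\cX_k$ be the closure of the space of these valuations. For $1\leq k\leq n-1$, put
\[
 \cY_k=\{\mu\in\CV^-:\mu(K)=0\text{ if $\dim K\leq k$ or $K$ contains a great $(k-1)$-sphere}\}.
\]
Write $K^\circ$ for the polar of $K$.

\begin{theorem}[Spherical Irreducibility Theorem]\label{thm:odd}
Let $n\geq2$.
\begin{enumerate}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\item The $2n$ spaces $\cX_0,\ldots,\cX_n,\cY_1,\ldots,\cY_{n-1}$ are irreducible and pairwise inequivalent representations of $G$.
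\item Every closed $G$-invariant subspace of $\CV^-$ is the closed span of a unique subfamily of these spaces.
\item Every smooth odd valuation is a sum of $2n$ smooth valuations, one from each space, in exactly one way. The smooth members of $\cX_k$ are precisely the integrals \eqref{eq:crofton}.
\item The map $\mu\mapsto(K\mapsto\mu(K^\circ))$ carries $\cX_k$ onto $\cX_{n-k}$ and $\cY_k$ onto $\cY_{n-k}$.
\end{enumerate}
\end{theorem}

The spaces $\cX_k$ and $\cY_k$ take the places of the even and odd translation-invariant valuations of degree $k$, and (iii) is a McMullen decomposition on the sphere. Oddness is not a local restriction: on compact regions, every continuous valuation on Euclidean or hyperbolic space comes from $\CV^-$ (Corollary~\ref{cor:local}).

By \cite[Lemma~7.2]{Fu}, the even valuations correspond to valuations on real elliptic space. Here the answer is different. Let $\Val_k^\pm$ denote the even and odd continuous translation-invariant valuations of degree $k$. The smooth members of $\CV^+$ have a filtration whose $k$th quotient is $I_k^+\oplus I_k^-$, where $I_k^\pm$ is the space of antipodally invariant smooth sections of $\Val_k^\pm(T\Sph^n)$. In \eqref{eq:names}, we specify pairwise inequivalent infinite-dimensional irreducible representations
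\[
 R_1,\ldots,R_n,\qquad B_1,\ldots,B_{n-1},\qquad S_2,\ldots,S_{n-1}
\]
by their Langlands parameters. Write $\one$ for the trivial representation.

\begin{theorem}[Composition Factors of Even Valuations]\label{thm:even}
Let $n\geq2$, and omit any symbol whose index is out of range.
\begin{enumerate}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\item For $0\leq k\leq n$, the composition factors of $I_k^+$ are $\one,R_k,B_k,R_{k+1}$, each once.
\item For $1\leq k\leq n-1$, the composition factors of $I_k^-$ are $S_k,B_k,S_{k+1}$, each once.
\end{enumerate}
Hence $\CV^+$ has length $7n-5$. The trivial representation occurs $n+1$ times, and each $R_j$, $B_j$, and $S_j$ occurs twice. The space $\CV$ has length $9n-5$.
\end{theorem}

The $n+1$ trivial factors account for the spherical quermassintegrals. All projective images of the quermassintegrals together generate only $2n+1$ of the $9n-5$ factors (Corollary~\ref{cor:quermass}). Unlike $\CV^-$, the space $\CV^+$ is not semisimple, because the constants have no invariant complement in $I_0^+=C^\infty(\mathbb{RP}^n)$. We determine its factors and their multiplicities, but not all extensions between them.

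Our proof uses Alesker's irreducibility theorem and his theory of smooth valuations \cite{AleskerII,AleskerIV}. A new proof of the former is in \cite{HofstaetterKnoerr}, and translation-invariant curvature and area measures are treated in \cite{SchuhmacherWannerer,KnoerrArea}. Knoerr \cite{KnoerrSphere} applied smoothing by $G$ to the spherical Hadwiger problem. He obtained Alesker's scaling filtration \cite{AleskerI} on each fixed polytope, and noted that the corresponding approximation problem for convex bodies was open. Section~\ref{sec:regularity} supplies the uniform estimate that we need. It averages intersections with half-spaces, an idea that also underlies Alesker's product.

The quotients of the filtration are induced representations, so their irreducibility does not follow from that of the fibers. We analyze them through the Langlands classification. The model is the description of even translation-invariant valuations as the image of an intertwining operator, due to Alesker and Bernstein \cite{AleskerBernstein}. Polarity and Poincar\'e duality then split the odd part. For the even part, we use translation functors and the harmonic analysis of Alesker, Bernig, and Schuster \cite{ABS}.

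\section{Preliminaries}\label{sec:preliminaries}

\subsection{Spherical convex sets and extension}
Two members of $\K$ \emph{touch} if they intersect and their cones are weakly separated by a linear hyperplane. We use two standard facts \cite[Section~6.5]{SchneiderWeil}. For fixed $K,A\in\K$, the rotations $\vartheta$ for which $K$ touches $\vartheta A$ form a null set. If $K_i\to K$ and $K$ does not touch $A$, then $K_i\cap A\to K\cap A$.

\begin{lemma}\label{lem:extension}
A continuous valuation $\mu$ on the proper sets extends uniquely to a valuation $\overline\mu$ on $\K$. The extension is continuous, and $\|\overline\mu\|\leq3^m\sup|\mu|$.
\end{lemma}

\begin{proof}
Wang and Wu \cite{WangWu} proved existence and uniqueness; see also \cite[Lemma~6.1]{Fu}. Their formula is $\overline\mu(K)=\sum_A\pm\mu(K\cap A)$, where $A$ runs over the $3^m-1$ nonempty spherical cells of the coordinate fan. This gives the bound. By uniqueness, the fan may be rotated. For continuity at $K$, rotate it so that no cell touches $K$.
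\end{proof}

Together with dominated convergence, these facts show that \eqref{eq:crofton} defines a member of $\CV$ that depends continuously on $\rho$.

Polarity is a homeomorphism of $\K$, and $(gK)^\circ=g^{-\mathsf T}K^\circ$. If $K\cup L\in\K$, then $(K\cup L)^\circ=K^\circ\cap L^\circ$ and $(K\cap L)^\circ=K^\circ\cup L^\circ$; see \cite[Chapter~1]{SchneiderCones}. An odd valuation vanishes at $\Sph^n=\varnothing^\circ$. Therefore $(\Pi\mu)(K)=\mu(K^\circ)$ defines an isometric involution of $\CV^-$ with
\begin{equation}\label{eq:polarity}
 \Pi(g\mu)=g^{-\mathsf T}\Pi\mu\qquad(g\in G).
\end{equation}

\subsection{Translation-invariant and smooth valuations}
Let $\Val=\bigoplus_{k=0}^n\Val_k$ be McMullen's decomposition of the Banach space of continuous translation-invariant valuations on $\R^n$. The spaces $\Val_0$ and $\Val_n$ are spanned by the Euler characteristic and volume. Every nonzero $\Val_k^\pm$ is an irreducible admissible representation of $\GL(n,\R)$ \cite{AleskerIrr}. A member of $\Val_k^+$ is determined by its restrictions to $k$-dimensional subspaces, and these are multiples of volume \cite{Klain}. A member of $\Val_k^-$ vanishes on such subspaces and is determined by its restrictions to $(k+1)$-dimensional subspaces \cite{SchneiderSimple,AleskerIrr}. A superscript $\infty$ denotes smooth vectors.

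Alesker's space $V^\infty(\Sph^n)$ consists of the valuations obtained by integrating smooth forms over a set and over its normal cycle. They are continuous on proper sets and define smooth vectors of $\CV$. We use the following properties \cite{AleskerII,AleskerIV,AleskerSurvey}.
\begin{enumerate}
\item[(A1)] Let $\cW_k$ consist of the $\phi\in V^\infty(\Sph^n)$ with $\phi(x+tK)=O(t^k)$ in every chart. Then $\cW_{n+1}=0$. The \emph{symbol} $\lim_{t\to0^+}t^{-k}\phi(x+tK)$ identifies $\cW_k/\cW_{k+1}$ with the space of smooth sections of $\Val_k^\infty(T\Sph^n)$.
\item[(A2)] The pairing $(\phi,\psi)\mapsto(\phi\cdot\psi)(\Sph^n)$ given by Alesker's product is continuous, nondegenerate, and invariant under diffeomorphisms.
\end{enumerate}

\subsection{Representations of general linear groups}
We work with smooth admissible Fr\'echet representations of moderate growth and finite length. By the Casselman--Wallach theorem, they are equivalent to Harish-Chandra modules, and morphisms have closed image. The closed invariant subspaces of an admissible Banach representation correspond to the submodules of its Harish-Chandra module. For these facts, see \cite[Chapters~3 and~11]{Wallach}.

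Write $\pi\times\pi'$ for normalized induction from the block upper triangular subgroup. It is exact and associative. If $\pi\times\pi'$ is irreducible, it is isomorphic to $\pi'\times\pi$; we then say that $\pi$ and $\pi'$ \emph{commute}.

For $\eta=\pm1$, let $[c]^\eta$ be the character of $\R^\times$ with values $x^{c-(m+1)/2}$ at $x>0$ and $\eta$ at $-1$. For integers $a\leq b$, let $[a,b]^\eta$ be the character $[\frac{a+b}2]^\eta\circ\det$ of $\GL(b-a+1,\R)$. We omit the sign $+$, and we omit a factor $[a,b]$ with $b<a$. Thus $[1,m]=\one$. For $a<b$ and $\eta=(-1)^{b-a-1}$, let $D(a,b)$ be the discrete series quotient of $[a]\times[b]^\eta$.

The character $[c]^\eta$ has \emph{label} $c$ and \emph{exponent} $c$. The representation $D(a,b)$ has labels $a,b$ and exponent $(a+b)/2$. The labels of a product are those of its factors. They encode the infinitesimal character, and they will always be integers.

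An \emph{$\Orth(r)$-type} is an irreducible representation of $\Orth(r)$. These are indexed by the Young diagrams whose first two columns have at most $r$ boxes in total. The restriction of a type $\kappa$ to $\Orth(1)\times\Orth(r-1)$ contains, once each, the $\Orth(r-1)$-types $\lambda$ with
\begin{equation}\label{eq:interlace}
 \kappa_1\geq\lambda_1\geq\kappa_2\geq\lambda_2\geq\cdots,
\end{equation}
and $-1\in\Orth(1)$ acts on $\lambda$ by $(-1)^{|\kappa|-|\lambda|}$ \cite{Proctor}.

We need the Langlands classification \cite{Knapp,VoganGL} and the reducibility of homogeneous functions \cite{HoweLee,Gourevitch}, in the following form.
\begin{enumerate}
\item[(L)] Irreducible representations $L$ with integer labels correspond bijectively to multisets $\{\delta_1,\ldots,\delta_r\}$ of representations $[c]^\eta$ and $D(a,b)$, called \emph{parameters}. Order the $\delta_i$ by nondecreasing exponents. Then $L$ is the only irreducible subrepresentation of $\delta_1\times\cdots\times\delta_r$ and the only irreducible quotient of $\delta_r\times\cdots\times\delta_1$, and it occurs once in each. If all exponents are equal, these products are irreducible.

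The lowest orthogonal type of $L$ occurs once in $L$. It has a row of length $b-a+1$ for each $D(a,b)$ and a row of length one for each $[c]^-$. The contragredient of $L$ is its twist by $g\mapsto g^{-\mathsf T}$, and is obtained by replacing each label $c$ with $m+1-c$. The parameter of $[a,b]^\eta$ is $\{[a]^\eta,\ldots,[b]^\eta\}$.
\item[(R)] The product $[a,b]\times[c]^\eta$ is reducible exactly when $c>b$ and $\eta=(-1)^{c-b-1}$, or $c<a$ and $\eta=(-1)^{a-c-1}$. It then has length two, with one finite-dimensional factor.
\end{enumerate}

\begin{lemma}\label{lem:sandwich}
Let $\pi_1,\ldots,\pi_r$ be irreducible, with every exponent of $\pi_i$ at most every exponent of $\pi_{i+1}$. Let $L$ be the irreducible representation whose parameter is the union of their parameters. Then $L$ is the only irreducible subrepresentation of $\pi_1\times\cdots\times\pi_r$ and the only irreducible quotient of $\pi_r\times\cdots\times\pi_1$, and it occurs once in each. A nonzero representation that embeds in the first product and is a quotient of the second is isomorphic to $L$.
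\end{lemma}

\begin{proof}
The first assertion follows by applying (L) to each $\pi_i$ and using exactness. A representation $M$ as in the second assertion has $L$ as its only irreducible subrepresentation and maps onto $L$. Since $L$ occurs once in $M$, the kernel of this map contains no irreducible subrepresentation. Hence the kernel is zero.
\end{proof}

The irreducible representations of $G$ that concern us have labels $1,\ldots,m$. We list part of a parameter in angle brackets, with the convention that every remaining label $i$ contributes $[i]^+$. Define
\begin{equation}\label{eq:names}
\begin{aligned}
 X_k&=\langle[k+1]^-\rangle&&(0\leq k\leq n),\\
 Y_k&=\langle D(k,k+2)\rangle&&(1\leq k\leq n-1),\\
 R_j&=\langle D(j,j+1)\rangle&&(1\leq j\leq n),\\
 B_k&=\langle D(k,k+2),[k+1]^-\rangle&&(1\leq k\leq n-1),\\
 S_j&=\langle D(j-1,j+1),D(j,j+2)\rangle&&(2\leq j\leq n-1).
\end{aligned}
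\end{equation}

\subsection{Translation functors}
These are used only for even valuations. Let $E_a\pi$ be the summand of $\pi\otimes(\text{dual standard representation})$ in which one label $a$ has been lowered to $a-1$. Similarly, let $F_a$ raise one label $a$ to $a+1$, using the standard representation. Both functors are exact.
\begin{enumerate}
\item[(T1)] The representation $E_a(\pi\times\pi')$ has a two-step filtration with quotients $E_a\pi\times\pi'$ and $\pi\times E_a\pi'$. The same holds for $F_a$. Moreover,
\[
 E_b\cdots E_{a+1}E_a[a,b]^\eta=[a-1,b-1]^{-\eta},\qquad F_a[a]^\eta=[a+1]^{-\eta},
\]
and $E_bD(a,b)=D(a,b-1)$, where $D(a,a)$ means $[a]^+\times[a]^-$.
\item[(T2)] Suppose that $a$ occurs once among the labels. Then $E_a$ sends each irreducible representation to an irreducible one or to zero. Inequivalent irreducibles with nonzero images have inequivalent images. If, in addition, $a-1$ is not a label, then $E_a$ is an equivalence.
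\item[(T3)] Let $L$ be irreducible with distinct labels, and let $w$ be the involution of the labels that exchanges $a$ and $b$ for each $D(a,b)$ in its parameter. For labels $i$ and $i+1$, write $i\in\tau(L)$ if $w(i)<w(i+1)$ and, in case both labels are fixed by $w$, their signs agree. Then
\[
 E_{i+1}L=0\quad\Longleftrightarrow\quad F_iL=0\quad\Longleftrightarrow\quad i\in\tau(L).
\]
If the labels of $L$ are $1,\ldots,m$, a composite of functors as in (T2) annihilates $L$ exactly when it merges two labels $i,i+1$ with $i\in\tau(L)$.
\end{enumerate}
Statement (T1) follows from the tensor identity for induced representations. Statements (T2) and (T3) are the translation principle and the computation of the $\tau$-invariant, specialized to general linear groups; see \cite{SpehVogan} and \cite[Chapter~7 and Theorem~8.5.18]{VoganBook}.

\section{Regularity of smooth vectors}\label{sec:regularity}

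To apply (A1), we must rescale a valuation at a point, uniformly in the convex body. We do so by expressing it through a smooth family of translation-invariant valuations.

Let $\cE$ be the Fr\'echet space of continuous valuations on compact convex subsets of $\R^n$, with locally uniform convergence. Put $(T_y\mu)(K)=\mu(K+y)$. Let $\cE^\infty$ be the space of smooth vectors for $T$, and let $\partial_j$ be the derivative in the direction of the $j$th basis vector $u_j$. Write $K^{j,a}=K\cap\{x_j\geq a\}$. For $\mu\in\cE^\infty$ and $\alpha\leq\min_Kx_j$, define
\[
 (N_j\mu)(K)=\mu(K-\alpha u_j)-\int_\alpha^\infty(\partial_j\mu)(K^{j,a}-au_j)\dd a.
\]

\begin{lemma}\label{lem:inversion}
The operator $N_j$ is well defined and continuous on $\cE^\infty$. Its values are invariant under translations along $u_j$, and it commutes with $T_y$ for $y\perp u_j$. For $\alpha\leq\min_Kx_j$,
\begin{equation}\label{eq:inversion}
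 \mu(K)=(N_jT_{\alpha u_j}\mu)(K)+\int_\alpha^\infty(N_jT_{au_j}\partial_j\mu)(K^{j,a})\dd a.
\end{equation}
\end{lemma}

\begin{proof}
We first check the properties of $N_j$. The integrand vanishes for $a>\max_Kx_j$, and $K^{j,a}=K$ for $a\leq\min_Kx_j$. Hence the derivative of the definition with respect to $\alpha$ is zero. Shifting $K$ and $\alpha$ together proves invariance along $u_j$. Each term is a valuation in $K$. The map $K\mapsto K^{j,a}$ is continuous at $K$ unless $a=\max_Kx_j$, so $N_j\mu$ is continuous by dominated convergence. The formula also shows that $N_j:\cE^\infty\to\cE$ is continuous and commutes with $T_y$ for $y\perp u_j$. Together with invariance along $u_j$, this gives continuity into $\cE^\infty$.

For \eqref{eq:inversion}, put $v(a,s)=\mu(K^{j,a}+su_j)$. For $c\geq\alpha$,
\[
 (N_jT_{bu_j}\mu)(K^{j,c})=v(c,b-c)-\int_c^\infty v_s(a,b-a)\dd a.
\]
The right-hand side of \eqref{eq:inversion} therefore equals
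\[
 v(\alpha,0)-\int_\alpha^\infty v_s(a,\alpha-a)\dd a+\int_\alpha^\infty v_s(c,0)\dd c
 -\int_\alpha^\infty\!\!\int_\alpha^a v_{ss}(a,c-a)\dd c\dd a.
\]
The inner integral is $v_s(a,0)-v_s(a,\alpha-a)$. Only $v(\alpha,0)=\mu(K)$ remains.
\end{proof}

Thus $N=N_1\cdots N_n$ maps $\cE^\infty$ continuously into $\Val$. Let $N^{(l)}$ be its component of degree $l$.

\begin{lemma}\label{lem:scaling}
Let $\mu\in\cE^\infty$, and suppose that $N^{(l)}T_y\mu=0$ for all $l<k$ and all $y$. If $k=n+1$, then $\mu=0$. If $k\leq n$, then
\[
 t^{-k}\mu(tK)\longrightarrow(N^{(k)}\mu)(K)\qquad(t\to0^+),
\]
uniformly for $K$ contained in a fixed bounded set.
\end{lemma}

\begin{proof}
The functions $\nu_l(y)=N^{(l)}T_y\mu$ are smooth with values in $\Val_l$. Let $K\subseteq[-r,r]^n$. Apply \eqref{eq:inversion} to $tK$ with $\alpha=-tr$, successively for $j=n,\ldots,1$, and substitute $a=tz_j$. By homogeneity,
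\[
 \mu(tK)=\sum_{J\subseteq\{1,\ldots,n\}}\sum_{l=0}^nt^{l+|J|}
 \int_{[-r,r]^J}(\partial_J\nu_l)(tz)\bigl(K\cap\{x_j\geq z_j:j\in J\}\bigr)\dd z_J.
\]
Here $\partial_J=\prod_{j\in J}\partial_j$, and $z_i=-r$ for $i\notin J$. All terms with $l<k$ vanish, which settles the case $k=n+1$. For $k\leq n$, the term with $l=k$ and $J=\varnothing$ is $t^k\nu_k(tz)(K)$. All others are uniformly $O(t^{k+1})$.
\end{proof}

Identify $\R^n$ with an open hemisphere by sending $x$ to the ray through $(1,x)$. Translations of $\R^n$ are induced by elements of $G$, so restriction maps $\CV^\infty$ continuously into $\cE^\infty$. The stabilizer $P^+$ of the point $0\in\R^n$ consists of the matrices
\begin{equation}\label{eq:stabilizer}
 p=\begin{pmatrix}a&b\\0&h\end{pmatrix},\qquad a>0,\quad h\in\GL(n,\R).
\end{equation}
The differential of $p$ at $0$ is $\mathrm dp=a^{-1}h$.

\begin{proposition}\label{prop:regularity}
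We have $\CV^\infty=V^\infty(\Sph^n)$.
\end{proposition}

\begin{proof}
Let $\cF_k$ consist of the $\mu\in\CV^\infty$ with $N^{(l)}(g\mu)=0$ for all $l<k$ and $g\in G$. By Lemmas~\ref{lem:scaling} and~\ref{lem:extension}, $\cF_{n+1}=0$. For $\mu\in\cF_k$, the function
\[
 s:G\to\Val_k,\qquad s(g)(K)=N^{(k)}(g^{-1}\mu)(K)=\lim_{t\to0^+}t^{-k}\mu(g(tK)),
\]
is smooth, and it vanishes exactly when $\mu\in\cF_{k+1}$. By induction on $k$, this limit formula also gives $\cW_k\subseteq\cF_k$, and $s$ is the symbol when $\mu\in\cW_k$. In particular, $V^\infty(\Sph^n)$ embeds in $\CV^\infty$.

For $p\in P^+$, the convex bodies $t^{-1}p(tK)$ converge to $\mathrm dp(K)$. The uniformity in Lemma~\ref{lem:scaling} yields $s(gp)=(\mathrm dp)^{-1}s(g)$. Since $\mathrm dp$ ranges over $\GL(n,\R)$, the function $s$ is smooth with values in $\Val_k^\infty$. It is thus a smooth section of $\Val_k^\infty(T\Sph^n)$. By (A1), it is the symbol of some $\phi\in\cW_k$, and then $\mu-\phi\in\cF_{k+1}$. Descending induction gives $\cF_k=\cW_k$. The topologies agree by the open mapping theorem.
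\end{proof}

The proof that $\cF_{n+1}=0$ applies to spheres of every dimension. We will use it in the following form:
\begin{equation}\label{eq:vanishing}
\begin{gathered}
 \text{if $\mu\in\CV^\infty$ and $\mu(g(tK))=o(t^d)$ for all $g\in G$ and all $K\subseteq\R^d$,}\\
 \text{then $\mu$ vanishes on all sets of dimension at most $d$.}
\end{gathered}
\end{equation}
Indeed, by Lemma~\ref{lem:scaling}, the restriction of $\mu$ to each great $d$-sphere lies in the term $\cF_{d+1}=0$ for that sphere.

\section{The quotients of the filtration}\label{sec:quotients}

We now write the quotients in (A1) as products and record their orthogonal types. For $\eps=\pm$, put $V_k^\eps=(\Val_k^\eps)^\infty\otimes|\det|^{1/2}$.

The matrix \eqref{eq:stabilizer} acts on $\Val_k$ as $a^kh$, and its modulus is $a^n|\det h|^{-1}$. Inducing in stages from $P^+$, through the stabilizer of a line, gives
\[
 \cW_k/\cW_{k+1}\cong\bigoplus_{\eps,\eta=\pm}[k+1]^\eta\times V_k^\eps.
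\]
The antipodal map acts on a summand by $\eps\eta$. Hence the summands belonging to even and odd valuations are, respectively,
\[
 I_k^\eps=[k+1]^\eps\times V_k^\eps,\qquad J_k^\eps=[k+1]^{-\eps}\times V_k^\eps.
\]
In particular, $\CV$ is admissible and has finite length.

\begin{lemma}\label{lem:parameters}
There are embeddings
\begin{align*}
 V_k^+&\hookrightarrow[1,k]\times[k+2,m]&&(0\leq k\leq n),\\
 V_k^-&\hookrightarrow[1,k-1]\times D(k,k+2)\times[k+3,m]&&(1\leq k\leq n-1).
\end{align*}
The parameter of $V_k^\eps$ is the union of the parameters of the factors, and $V_k^\eps$ is a quotient of the product in the reverse order.
\end{lemma}

\begin{proof}
After the twist by $|\det|^{1/2}$, smooth functions on the Grassmannian of $k$-planes in $\R^n$ form the representation $[2,k+1]\times[k+2,m]$. Replacing functions by Lebesgue measures on the $k$-planes lowers the first block by one. The first embedding is therefore Klain's restriction map.

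Restriction to $(k+1)$-planes likewise embeds $V_k^-$ in $U\times[k+3,m]$, where $U$ is the twist of $(\Val_k^-(\R^{k+1}))^\infty$ by $[2,k+2]$. By McMullen \cite{McMullenCont}, the members of $U$ are integrals against the surface area measure of odd $1$-homogeneous functions on the dual space. These functions are unique up to linear ones. Thus $U$ is the quotient of $[1,k]\times[k+2]^-$ by the linear functions. Consider the composite
\[
 [1,k]\times[k+2]^-\hookrightarrow[1,k-1]\times[k]\times[k+2]^-\longrightarrow[1,k-1]\times D(k,k+2).
\]
It restricts a function to each two-dimensional subspace and reduces the result modulo linear functions. Its kernel consists of the linear functions, so it embeds $U$. The last assertion follows from Alesker's irreducibility theorem and Lemma~\ref{lem:sandwich}.
\end{proof}

\begin{lemma}\label{lem:types}
The $\Orth(n)$-types of $V_k^\eps$ are the diagrams $\lambda$ with at most $\min(k,n-k)$ rows, no row of length one, $\lambda_2\leq2$, and $(-1)^{\lambda_1}=\eps$. Each occurs once. Consequently, the multiplicity of an $\Orth(m)$-type $\kappa$ in $[c]^\eta\times V_k^\eps$ is the number of these $\lambda$ that satisfy \eqref{eq:interlace} and $(-1)^{|\kappa|-|\lambda|}=\eta$.
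\end{lemma}

\begin{proof}
By \cite[Theorem~1.1]{ABS}, $\Val_k$ restricts to $\SO(n)$ as the sum of all these diagrams, each taken once. For $n=2$, this is the Fourier expansion on the circle. It remains to identify the parity and to exclude twists by the determinant. Such a twist either preserves $\lambda$ or produces a diagram with more than $n/2$ rows.

The $\Orth(r)$-types with an $\Orth(p)\times\Orth(r-p)$-fixed vector are the diagrams with at most $\min(p,r-p)$ rows, all of even length. So Klain's embedding excludes twists in $\Val_k^+$. By \cite{AleskerBernstein}, every listed $\lambda$ with $\lambda_1$ even occurs there. Hence $\Val_k^-$ accounts for those with $\lambda_1$ odd.

If $n$ is odd, a twist in $\Val_k^-$ is excluded because $-\mathrm{id}$ acts by $-1=(-1)^{|\lambda|}$. Suppose that $n$ is even. By the proof of Lemma~\ref{lem:parameters}, each type in $\Val_k^-$ has an $\Orth(k)\times\Orth(n-k-1)$-fixed vector. Branching to $\Orth(n-1)$ bounds its number of rows by $\min(k,n-k-1)+1\leq n/2$. The final assertion is Frobenius reciprocity.
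\end{proof}

\section{Classification of odd valuations}\label{sec:odd}

We first show that the odd quotients are irreducible. We then split the filtration and identify the summands geometrically.

\begin{proposition}\label{prop:irreducible}
We have $J_k^+\cong X_k$ for $0\leq k\leq n$, and $J_k^-\cong Y_k$ for $1\leq k\leq n-1$.
\end{proposition}

\begin{proof}
By (R), $[k+1]^-$ commutes with $[1,k]$ and with $[k+2,m]$. Lemma~\ref{lem:parameters} therefore gives a surjection and an embedding
\[
 [k+2,m]\times[k+1]^-\times[1,k]\twoheadrightarrow J_k^+\hookrightarrow[1,k]\times[k+1]^-\times[k+2,m].
\]
By Lemma~\ref{lem:sandwich}, $J_k^+\cong X_k$.

Similarly, $[k+1]^+$ commutes with $[1,k-1]$ and with $[k+3,m]$ by (R). It commutes with $D(k,k+2)$ by (L), since the exponents are equal. Hence $J_k^-$ embeds in
\[
 [1,k-1]\times[k+1]^+\times D(k,k+2)\times[k+3,m]
\]
and is a quotient of the reverse product. Lemma~\ref{lem:sandwich} gives $J_k^-\cong Y_k$.
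\end{proof}

\begin{proposition}\label{prop:semisimple}
The Harish-Chandra module $M$ of $\CV^-$ is isomorphic to
\[
 \bigoplus_{k=0}^nX_k\oplus\bigoplus_{k=1}^{n-1}Y_k.
\]
\end{proposition}

\begin{proof}
By Propositions~\ref{prop:regularity} and~\ref{prop:irreducible}, these $2n$ inequivalent modules are the composition factors of $M$, each occurring once. For a module $Q$, let $Q^\#$ be its contragredient twisted by $g\mapsto g^{-\mathsf T}$. This operation is exact and contravariant, and it fixes each irreducible factor of $M$ by (L).

The pairing (A2) is invariant under the antipodal map, so it is nondegenerate on odd valuations. By admissibility, it identifies $M$ with its contragredient. By \eqref{eq:polarity}, $M$ is also isomorphic to its twist. Thus $M\cong M^\#$.

Let $Q\subseteq M$ be the sum of all irreducible submodules. Applying $\#$ gives a surjection $M\to Q^\#\cong Q$. Since $M$ is multiplicity-free, the kernel has no composition factor in common with $Q$. It therefore contains no irreducible submodule and is zero. Hence $M=Q$.
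\end{proof}

From now on, $X_k$ and $Y_k$ also denote the corresponding summands of $(\CV^-)^\infty$. Every closed invariant subspace is a sum of some of them. In particular, $X_k$ and $Y_k$ lie in $\cW_k$, and the symbol maps them isomorphically onto $J_k^+$ and $J_k^-$.

\begin{proof}[Proof of Theorem~\ref{thm:odd}]
We show that $\cX_k$ and $\cY_k$ are the closures of $X_k$ and $Y_k$ in $\CV$, that $X_k$ consists of the integrals \eqref{eq:crofton}, and that $\Pi$ acts as stated. All assertions then follow from Proposition~\ref{prop:semisimple}.

A member of $\cH_k$ is given by a flag of subspaces of dimensions $m-k-1$ and $m-k$, together with an orientation of their quotient. The odd smooth measures on $\cH_k$ therefore form the representation
\[
 [k+2,m]\times[k+1]^-\times[1,k].
\]
Its only irreducible quotient is $X_k$, by Lemma~\ref{lem:sandwich}. The map $\rho\mapsto\mu_\rho$ is continuous and equivariant. It is nonzero: for a small ball $K$, there is a nonempty open set of $H$ that meet $K$ and miss $-K$. Its image is closed and semisimple, and hence equals $X_k$. This identifies $\cX_k$.

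By \eqref{eq:polarity} and (L), $\Pi$ maps each summand onto the one isomorphic to its contragredient. Thus
\begin{equation}\label{eq:exchange}
 \Pi X_l=X_{n-l},\qquad\Pi Y_l=Y_{n-l}.
\end{equation}

To identify $\cY_k$, let $Z_d$ be the space of smooth odd valuations that vanish on all sets of dimension at most $d$. By \eqref{eq:vanishing}, it contains $X_l$ and $Y_l$ for $l>d$. It also contains $Y_d$, because an odd symbol of degree $d$ vanishes on $d$-dimensional bodies. On the other hand, by the theorems of Klain and Schneider, $X_l$ does not vanish identically in dimension $l$, and $Y_l$ does not vanish identically in dimension $l+1$. Since $Z_d$ is closed and invariant,
\[
 Z_d=\bigoplus_{l>d}X_l\oplus\bigoplus_{l\geq d}Y_l.
\]
A set $K$ contains a great $(k-1)$-sphere exactly when $\dim K^\circ\leq n-k$. Hence the smooth members of $\cY_k$ form the space $Z_k\cap\Pi Z_{n-k}$. By \eqref{eq:exchange},
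\[
 \Pi Z_{n-k}=\bigoplus_{l<k}X_l\oplus\bigoplus_{l\leq k}Y_l.
\]
The intersection is $Y_k$. Smooth vectors are dense in $\cY_k$, so the proof is complete.
\end{proof}

\section{Composition factors of even valuations}\label{sec:even}

For even valuations, the commutations in Proposition~\ref{prop:irreducible} fail. We separate the factors of $I_k^\eps$ by their $\tau$-invariants. By Lemma~\ref{lem:parameters} and (T3), $E_{i+1}V_k^\eps=0$ for $i\notin\{k,k+1\}$. Then (T1) gives $E_{i+1}I_k^\eps=0$ for the same $i$. Thus every composition factor $L$ of $I_k^\eps$ satisfies
\begin{equation}\label{eq:tau}
 \tau(L)\supseteq\{1,\ldots,n\}\setminus\{k,k+1\}.
\end{equation}

\begin{lemma}\label{lem:large}
For $1\leq k\leq n-1$, each of $I_k^+$ and $I_k^-$ has exactly one composition factor $L$, counted with multiplicity, such that $k,k+1\notin\tau(L)$. In both cases, $L=B_k$.
\end{lemma}

\begin{proof}
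Put
\[
 \Psi'=(E_{m-1}\cdots E_{k+1})(E_m\cdots E_{k+2}),\qquad\Psi=\Psi'E_{k+1}.
\]
The functor $\Psi$ changes the labels $1,\ldots,m$ into $1,\ldots,m-2$ with two extra copies of $k$. Each step satisfies the hypothesis of (T2), and exactly the labels $k,k+1,k+2$ are merged. By (T3), $\Psi L\neq0$ if and only if $k,k+1\notin\tau(L)$. By exactness and (T2), it suffices to show that $\Psi I_k^+$, $\Psi I_k^-$, and $\Psi B_k$ are all isomorphic to
\[
 \Theta=[k]^+\times[k]^-\times[1,m-2],
\]
and that $\Theta$ is irreducible.

We begin with irreducibility. By (R), $[k]^\pm$ commutes with $[1,k]$ and with $[1,m-2]$. The character $[1,m-2]$ embeds in $[1,k]\times[k+1,m-2]$ and is a quotient of the reverse product. Hence $\Theta$ embeds in
\[
 [1,k]\times[k]^+\times[k]^-\times[k+1,m-2].
\]
Also, $\Theta\cong[1,m-2]\times[k]^-\times[k]^+$ is a quotient of the reverse of this product. By Lemma~\ref{lem:sandwich}, $\Theta$ is irreducible with parameter $\{[1],\ldots,[m-2],[k]^+,[k]^-\}$. In the same way, $[k]^\eps\times[1,m-2]$ is irreducible with parameter $\{[1],\ldots,[m-2],[k]^\eps\}$.

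Next we compute $\Psi'V_k^\eps$. The functor $E_m\cdots E_{k+2}$ is an equivalence on these labels. By (T1) and Lemma~\ref{lem:parameters}, it takes $V_k^+$ and $V_k^-$ to the irreducible subrepresentations of
\[
 [1,k]\times[k+1,m-1]^-\quad\text{and}\quad[1,k-1]\times D(k,k+1)\times[k+2,m-1]^-,
\]
respectively. By Lemma~\ref{lem:sandwich} and (T3), neither is annihilated by $E_{k+1}$. The remaining steps of $\Psi'$ are equivalences. Thus $\Psi'V_k^+$ and $\Psi'V_k^-$ are irreducible and embed in
\[
 [1,k]\times[k,m-2]\quad\text{and}\quad[1,k-1]\times[k]^+\times[k]^-\times[k+1,m-2].
\]
Comparing parameters gives $\Psi'V_k^\eps\cong[k]^\eps\times[1,m-2]$.

Since $k+1$ is not a label of $V_k^\eps$, (T1) yields
\begin{equation}\label{eq:walls}
 E_{k+1}I_k^\eps=[k]^{-\eps}\times V_k^\eps,\qquad F_{k+1}I_k^\eps=[k+2]^{-\eps}\times V_k^\eps.
\end{equation}
The functor $\Psi'$ lowers only labels greater than $k$. Therefore
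\[
 \Psi I_k^\eps\cong[k]^{-\eps}\times[k]^\eps\times[1,m-2]\cong\Theta.
\]

Finally, $k,k+1\notin\tau(B_k)$ by (T3), so $\Psi B_k$ is irreducible. Apply $\Psi$ to the embedding of $B_k$ in $[1,k-1]\times[k+1]^-\times D(k,k+2)\times[k+3,m]$. This embeds $\Psi B_k$ in
\[
 [1,k-1]\times[k]^+\times[k]^+\times[k]^-\times[k+1,m-2].
\]
Hence $\Psi B_k$ has the parameter of $\Theta$.
\end{proof}

\begin{lemma}\label{lem:small}
Every composition factor of $I_k^\eps$ other than $B_k$ is one of $\one$, $R_j$, and $S_j$, with $j\in\{k,k+1\}$. Their lowest types are $\varnothing$, $(2)$, and $(3,3)$, respectively.
\end{lemma}

\begin{proof}
Let $L$ be such a factor. By \eqref{eq:tau} and Lemma~\ref{lem:large}, $\tau(L)$ contains every index in $\{1,\ldots,n\}$ except possibly one $j\in\{k,k+1\}$. By (T3), the involution $w$ of $L$ is increasing on $\{1,\ldots,j\}$ and on $\{j+1,\ldots,m\}$. It cannot exchange two labels of the same block. Consequently, for some $r\geq0$, it exchanges $j-r+i$ with $j+i$ for $1\leq i\leq r$ and fixes the other labels. By (L), the lowest type $\kappa$ of $L$ has $r$ rows of length $r+1$ and $s$ rows of length one, where $s$ counts the negative signs in the parameter.

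The type $\kappa$ occurs in $I_k^\eps$, so it interlaces a diagram $\lambda$ from Lemma~\ref{lem:types}. Then $\kappa_3\leq\lambda_2\leq2$, which gives $r\leq2$. Two rows of length one in $\kappa$ would force such a row in $\lambda$, so $s\leq1$. The antipodal map acts trivially on $I_k^\eps$, and hence $|\kappa|=r(r+1)+s$ is even. Thus $s=0$. The cases $r=0,1,2$ give $\one$, $R_j$, and $S_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:even}]
By (R), $I_0^+$ and $I_n^+$ have length two, with one infinite-dimensional factor. By Lemma~\ref{lem:small}, their factors are $\one,R_1$ and $\one,R_n$. Assume from now on that $1\leq k\leq n-1$.

Lemma~\ref{lem:types} gives the following multiplicities of types.
\[
\begin{array}{c|ccc}
 &\varnothing&(2)&(3,3)\\\hline
 I_k^+&1&2&0\\
 I_k^-&0&0&q
\end{array}
\qquad
q=\begin{cases}0,&n=2,\\1,&n\geq3,\ k\in\{1,n-1\},\\2,&2\leq k\leq n-2.\end{cases}
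\]
Indeed, $(2)$ arises from $\lambda=\varnothing$ and $\lambda=(2)$. The type $(3,3)$ exists only for $m\geq4$. It arises from $\lambda=(3)$ and, when $\min(k,n-k)\geq2$, from $\lambda=(3,2)$. Since $B_k$ occurs in both $I_k^+$ and $I_k^-$, it contains none of these three types.

We first treat $I_k^+$. By the table and Lemma~\ref{lem:small}, it contains $\one$ once, no $S_j$, and at most two factors of the form $R_j$. Lemma~\ref{lem:types} shows that the type $(1)$ occurs in $[c]^-\times V_k^+$ but not in $[c]^+\times V_k^-$. By \eqref{eq:walls}, it therefore occurs in $E_{k+1}I_k^+$, but not in the subquotient $E_{k+1}B_k$ of $E_{k+1}I_k^-$. So $I_k^+$ has a factor other than $B_k$ that survives $E_{k+1}$. By (T3), this factor is $R_k$. The same argument with $F_{k+1}$ produces $R_{k+1}$. This proves (i).

For $I_k^-$, the table excludes $\one$ and the $R_j$. Each $S_j$ contains $(3,3)$ once, so there are exactly $q$ factors of this form. If $q\leq1$, then exactly $q$ of the symbols $S_k,S_{k+1}$ are defined, and (ii) follows. Suppose that $q=2$. The type $(3,3,1)$ occurs in $[c]^+\times V_k^-$, through $\lambda=(3,2)$. It does not occur in $[c]^-\times V_k^+$, since it forces $\lambda_1=3$. As before, \eqref{eq:walls} shows that $I_k^-$ has a factor other than $B_k$ that survives $E_{k+1}$, and one that survives $F_{k+1}$. These are $S_k$ and $S_{k+1}$, which proves (ii).

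Summing over $k$, the length of $\CV^+$ is
\[
 (n+1)+2n+2(n-1)+2(n-2)=7n-5.
\]
Theorem~\ref{thm:odd} contributes $2n$ further factors to $\CV$.
\end{proof}

\section{Consequences}\label{sec:consequences}

\subsection{Quermassintegrals and Crofton formulas}
For proper $K$, the spherical quermassintegral $U_k(K)$ is half the invariant probability that a great $(n-k)$-sphere meets $K$. By Lemma~\ref{lem:types}, each $\cW_k/\cW_{k+1}$ contains the trivial $\Orth(m)$-type once and does not contain the determinant type. Hence the $\SO(m)$-invariant members of $\CV$ form a space of dimension $n+1$, spanned by $U_0,\ldots,U_n$. This is the theorem of \cite{KnoerrSphere,WangWu} for convex sets. We can now say what these valuations generate.

\begin{corollary}\label{cor:quermass}
For $1\leq k\leq n$, the closed span of $GU_k$ is the closure of the space of Crofton integrals over great $(n-k)$-spheres against smooth measures. It has exactly one proper nonzero closed invariant subspace. This subspace comes from the measures of total mass zero and is equivalent to $R_k$. The closed span of $GU_0\cup\cdots\cup GU_n$ has length $2n+1$.
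\end{corollary}

\begin{proof}
The smooth measures on great $(n-k)$-spheres form the representation $Q=[k+1,m]\times[1,k]$. By Lemma~\ref{lem:sandwich}, its only irreducible quotient is $\one$, given by total mass. Thus the rotation-invariant measure generates $Q$.

By (T1), the $\tau$-invariant of each factor of $Q$ contains every index other than $k$. By Theorem~\ref{thm:even}, the image of $Q$ in $\CV^+$ can therefore have only the factors $\one,R_k,S_k$. The types of $Q$ have multiplicity one and rows of even length. This excludes $S_k$ and allows $\one$ and $R_k$ at most once each.

The image is not one-dimensional, because $U_k$ takes different values on projectively equivalent balls. Hence it has length two. Its only irreducible quotient is $\one$, so the extension does not split. For the last assertion, $U_0$ is $G$-invariant, the $R_k$ are inequivalent, and $U_0,\ldots,U_n$ are linearly independent.
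\end{proof}

The Crofton components of an odd valuation can be read off from its values on hemispheres.

\begin{corollary}\label{cor:hemispheres}
A member of $\cX_k$ is determined by its values on closed hemispheres of great $k$-spheres. A continuous odd valuation vanishes on the closed hemispheres of all great subspheres if and only if it lies in the closed span of $\cY_1,\ldots,\cY_{n-1}$.
\end{corollary}

\begin{proof}
Evaluation on $k$-dimensional hemispheres maps $(\CV^-)^\infty$ equivariantly into $[1,k]\times[k+1]^-\times[k+2,m]$. The only irreducible subrepresentation of this product is $X_k$, so all other summands are annihilated.

Let $K$ be a $k$-dimensional hemisphere. For almost every $H\in\cH_k$, the great spheres containing $K$ and $H$ meet in an antipodal pair. Exactly one of $H$ and $-H$ then meets $K$, and it does so in a single point. By uniqueness in Lemma~\ref{lem:extension}, formula \eqref{eq:crofton} remains valid for this $K$. Thus $\mu_\rho(K)\neq0$ for a suitable odd $\rho$. Both assertions now follow from Theorem~\ref{thm:odd}.
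\end{proof}

\subsection{Euclidean and hyperbolic convex sets}
Gnomonic projection and the Klein model identify $\R^n$ and $\mathbb H^n$, together with their convex sets, with open convex subsets $\Omega$ of an open hemisphere.

\begin{corollary}\label{cor:local}
Let $\mu$ be a continuous valuation on the compact convex subsets of $\Omega$, and let $B\subseteq\Omega$ be compact. Then $\mu$ agrees on the convex subsets of $B$ with a member of $\CV^-$. Consequently, $\mu$ is a locally uniform limit of sums of Crofton integrals \eqref{eq:crofton} and smooth members of $\cY_1,\ldots,\cY_{n-1}$.
\end{corollary}

\begin{proof}
Choose a compact convex $A\subseteq\Omega$ with $B\subseteq\operatorname{int}A$. Let $f$ be a continuous probability density on $\SO(m)$ such that $B\subseteq\vartheta A\subseteq\Omega$ for every $\vartheta$ in its support. By the facts on touching sets in Section~\ref{sec:preliminaries},
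\[
 \widetilde\mu(K)=\int_{\SO(m)}\mu(K\cap\vartheta A)f(\vartheta)\dd\vartheta
\]
is a continuous valuation on $\K$. For $K\subseteq B$, we have $\widetilde\mu(K)=\mu(K)$ and $\widetilde\mu(-K)=0$. The required odd valuation is $\widetilde\mu(K)-\widetilde\mu(-K)$. The last assertion follows from Theorem~\ref{thm:odd}(iii) and the density of smooth vectors.
\end{proof}

\end{document}
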